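\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand\sK{{\mathcal K}}
\newcommand\oK{\overline{\mathcal K}}
\newcommand\sO{{\mathcal O}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\bC{{\mathbb C}}
\newcommand\bH{{\mathbb H}}
\newcommand\bP{{\mathbb P}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fu{{\mathfrak u}}
\newcommand\fk{{\mathfrak k}}
\newcommand\fp{{\mathfrak p}}
\newcommand\Int{\operatorname{Int}}
\newcommand\proof{\noindent{\bf Proof.\ }}
\newcommand\qed{\hspace*{\fill}Q.E.D.\par\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The dual K\"ahler cones of higher degree}
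\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

By Kodaira's theorem, a rational point in the K\"ahler cone makes a compact
K\"ahler manifold $X$ projective. Following Huybrechts, Oguiso and Peternell
[OP04, Problem 0.1] asked what a rational interior point of the {\it dual} cone
implies. Such a point plays the role of a very positive curve. Here we ask the
same question for cycles of any dimension.

Let $n=\dim X$ and $0<k<n$. Let $\oK_k(X)\subset H^{k,k}(X,\bR)$ be the closure
of the set of classes of smooth closed strongly positive $(k,k)$-forms, and let
$$\sK_k^*(X)\subset H^{n-k,n-k}(X,\bR)$$
be its dual cone. Then $\sK_1^*(X)$ is the dual K\"ahler cone of [OP04]. The cone
$\sK_k^*(X)$ contains the classes of all effective $k$-cycles, and even of all
closed {\it weakly} positive currents of bidimension $(k,k)$. To be an interior
point is therefore a very weak form of strict positivity.

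\begin{problem}\label{prob}
Which algebraic dimensions $a(X)$ are possible when $\sK^*_k(X)$ has a rational
interior point? For which $k$ must $X$ be projective?
\end{problem}

The published work concerns $k=1$. For surfaces, projectivity was proved in
[Hu99] and [OP00]. For threefolds which are not simple non-Kummer, [OP04] gives
$a(X)\ge2$ when the interior point is an effective curve. Lin [Li24] removed the
effectivity assumption. He also showed in all dimensions that the Albanese torus
is projective, and that $X$ is projective if $c_1(X)=0$.

We determine, for all $n$ and $k$, whether projectivity follows, and we find the
largest possible algebraic dimension when it does not. The answer depends on the
parity of $k$, a phenomenon visible only in the range $1<k<n-1$.

\begin{theorem}\label{main}
Let $X$ be a compact K\"ahler manifold of dimension $n$, let $0<k<n$, and assume
that $\sK_k^*(X)$ has a rational interior point.
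\begin{description}
\item{(1)} If $k$ is odd or $k=n-1$, then $X$ is projective.
\item{(2)} If $k$ is even, then either $X$ is projective or $a(X)\le n-k-2$.
\end{description}
\end{theorem}

Conversely, on a projective manifold the $(n-k)$-th power of an ample class is a
rational interior point. The exceptions allowed in (2) occur for every pair
$(n,k)$, even for effective cycles, and the bound is attained.

\begin{theorem}\label{sharp}
Let $k\ge2$ be even and $n\ge k+2$. There is a compact K\"ahler manifold $X$ of
dimension $n$ with $a(X)=n-k-2$ which contains an effective $k$-cycle whose class
lies in $\Int\sK_k^*(X)$.
\end{theorem}

These examples are built from the quaternions. In fact every exception has the
cohomological symmetry of a hyperk\"ahler manifold.

\begin{theorem}\label{structure}
Let $X$ be as in (\ref{main}) and not projective.
\begin{description}
\item{(1)} $SU(2)$ acts on the algebra $H^*(X,\bR)$ and fixes all Hodge classes.
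There are a holomorphic $2$-form $\sigma$ of generic rank $2m\ge k+2$ and a nef
class $\beta$ of numerical dimension $2m$ such that $\beta$, ${\rm Re}\,\sigma$,
${\rm Im}\,\sigma$ span the adjoint representation.
\item{(2)} Every nef line bundle on $X$ has vanishing real Chern class. In
particular every holomorphic map from $X$ to a projective variety is constant.
\end{description}
\end{theorem}

A real $(p,p)$-form is {\it transverse} if it restricts to a positive volume form
on every complex $p$-plane. Closed transverse forms are the $p$-K\"ahler forms of
Alessandrini and Andreatta [AA87]. For them, Kodaira's theorem takes the
following shape.

\begin{corollary}\label{transverse}
Let $X$ be a compact K\"ahler manifold of dimension $n$ with a closed transverse
$(p,p)$-form whose class is rational, $0<p<n$. Then either $X$ is projective, or
$n-p$ is even and $a(X)=0$. The second case occurs whenever $n$ and $p$ are even.
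\end{corollary}

No classification theory is used. We study the group of automorphisms of the
cohomology algebra which fix the Hodge classes. The idea of exploiting the Hodge
circle inside such a group goes back to Deligne, see [Vo04], and also [LL97].
Using the theorem of Demailly and P\u aun, we show in sect.~2 that on a
non-projective manifold this group either moves a K\"ahler class to infinity, or
acts as it does for a twistor family or a degenerate twistor family. The models
for the last two cases are due to Verbitsky [Ve95], [Ve15].

Each case gives a path of positive classes against which we test the interior
point (sect.~3). As long as $k$ is smaller than the rank of the $2$-form
involved, powers of K\"ahler classes suffice. For larger $k$ we need positive
forms which are {\it differences} of products. We obtain them from an equation
of Monge--Amp\`ere type solved by Fang and Ma [FM24]. Sect.~4 treats the
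exceptional case and sect.~5 contains the examples.

\tableofcontents

\section{Preliminaries}

We fix notation, state the results to be quoted, and derive a positivity
criterion. Manifolds are connected and subvarieties are irreducible. Throughout,
$X$ is a compact K\"ahler manifold of dimension $n\geq 2$.

\begin{notations}\label{not}{\rm
(1) We write $H^{j,j}$ for $H^{j,j}(X,\bR)$. Its rational points are the
{\it Hodge classes}. A class in $H^{n-q,n-q}$ is said to have {\it dimension}
$q$. We identify $H^{n,n}$ with $\bR$, and we denote a subvariety or a
holomorphic form by the same letter as its class. Recall that a holomorphic form
with class zero vanishes.

(2) A real $(p,p)$-form is {\it weakly positive} if it is non-negative on every
complex $p$-plane. A $(k,k)$-form is {\it strongly positive} if at each point it
is a sum of forms $ie_1\wedge\bar e_1\wedge\dots\wedge ie_k\wedge\bar e_k$ with
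$e_j$ of type $(1,0)$. For $p+k=n$ these two cones are dual to each other, and
both are stable under pull-back [De12, III.1]. We use the notation $\oK_j(X)$ for
all $0\le j\le n$. Thus $\oK_1(X)$ is the nef cone.

(3) The {\it numerical dimension} of a nef class $\beta$ is the largest $j$ with
$\beta^j\ne0$.}
\end{notations}

From Demailly and P\u aun [DP04] we need

\begin{theorem}\label{DP}
(1) The K\"ahler cone is a connected component of the set of those $x\in H^{1,1}$
with $Z\cdot x^{\dim Z}>0$ for all subvarieties $Z\subset X$.\\
(2) A nef class $x$ with $x^n>0$ contains a K\"ahler current.
\end{theorem}

The mixed Hodge index theorem [Gr90], [DN06], extended by continuity, reads

\begin{theorem}\label{HI}
If $x_1,\dots,x_{n-2}$ are nef, the form $(x,y)\mapsto x\,y\,x_1\cdots x_{n-2}$
on $H^{1,1}$ has at most one positive eigenvalue. In particular, for K\"ahler
classes $x,y$ the sequence $x^jy^{n-j}$ is log-concave.
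\end{theorem}

The next result is due to Fang and Ma. It extends work of G.~Chen, Song and
Datar--Pingali on the $J$-equation and its relatives.

\begin{theorem}\label{FM}
Let $\rho$ be a K\"ahler form and $1\le r\le n-1$. Let $\Psi$ be a smooth closed
real $(r,r)$-form such that $\Psi-\delta\rho^r$ is weakly positive for some
$\delta>0$. Assume that
$$\int_Z\frac{\rho^q}{q!}>\int_Z\Psi\wedge\frac{\rho^{q-r}}{(q-r)!}$$
for all subvarieties $Z$ of dimension $q\ge r$, including $Z=X$. Then there are
a K\"ahler form $\varphi$ cohomologous to $\rho$ and a constant $b>0$ with
$$\frac{\varphi^n}{n!}=\Psi\wedge\frac{\varphi^{n-r}}{(n-r)!}+b\rho^n.$$
\end{theorem}

This is [FM24, Theorem 1.10] (arXiv numbering) for $\kappa=1$ and the form
$\Psi+b\rho^n$, the constant $b$ being determined by integration over $X$.

\begin{proposition}\label{basic}
Let $\omega$ be a K\"ahler class.
\begin{description}
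\item{(1)} A class $\alpha$ of dimension $k$ lies in $\Int\sK_k^*(X)$ if and only
if it is positive on $\oK_k(X)\setminus\{0\}$, and also if and only if for some
$\epsilon>0$
$$\alpha\cdot\theta\ge\epsilon\,\omega^{n-k}\cdot\theta
\qquad\text{for all }\theta\in\oK_k(X).\eqno(*)$$
\item{(2)} The cones $\oK_j$ are stable under products, under pull-back, and
under push-forward by submersions.
\item{(3)} If $x$ is nef with $x^n>0$ and $0\ne\theta\in\oK_j(X)$, then
$\theta\cdot x^{n-j}>0$.
\item{(4)} Let $F$ be an effective divisor and $\theta\in\oK_j(X)$, $j<n$, with
$F\cdot\theta=0$ in $H^{j+1,j+1}$. Then $\theta$ pulls back to zero on a
K\"ahler desingularisation of each component of $F$.
\end{description}
\end{proposition}

\proof (1) Represent $\omega$ by a K\"ahler form. For any real closed
$(n-j,n-j)$-form $\psi$, the forms $C\omega^{n-j}\pm\psi$ are weakly positive if
$C$ is large. Hence $\|\theta\|\le C'\,\theta\cdot\omega^{n-j}$ on $\oK_j(X)$. So
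the equation $\theta\cdot\omega^{n-j}=1$ cuts out a compact base of $\oK_j(X)$,
and (1) follows.

(2) This holds for forms. For push-forward use the duality in (\ref{not})(2).

(3) By (\ref{DP})(2), $x-\epsilon\omega$ contains a positive closed current for
small $\epsilon>0$, so it is non-negative on $\oK_{n-1}(X)$. Replacing one factor
at a time gives
$\theta\cdot x^{n-j}\ge\epsilon^{n-j}\theta\cdot\omega^{n-j}>0$.

(4) The numbers $D\cdot\theta\cdot\omega^{n-j-1}$, for the components $D$ of $F$,
are non-negative, so they all vanish. Now apply (3) on a desingularisation of
$D$, with $x$ the pull-back of $\omega$. \qed

\begin{proposition}\label{difference}
Let $\sigma$ be a holomorphic $2$-form with $\sigma^{m+1}=0$, where
$2\le 2m\le k\le n-1$, and put $\Lambda=(\sigma\bar\sigma)^m/(m!)^2$. Let $x$ be
a K\"ahler class and $c\ge0$. For $q\ge 2m$ put
$$\Theta^{(q)}=\frac{x^q}{q!}-c\,\Lambda\,\frac{x^{q-2m}}{(q-2m)!}.$$
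Assume that there is $\delta>0$ with $Z\cdot\Theta^{(q)}>\delta\,Z\cdot x^q$ for
all subvarieties $Z$ of dimension $q\ge2m$. Then $\Theta^{(k)}\in\oK_k(X)$.
\end{proposition}

\proof Choose a K\"ahler form $\rho\in x$. Theorem \ref{FM} applies with $r=2m$
and $\Psi=c\Lambda+\delta\rho^{2m}$. It gives a K\"ahler form $\varphi\in x$ with
$$\frac{\varphi^n}{n!}\ge c\,\Lambda\wedge\frac{\varphi^{n-2m}}{(n-2m)!}.$$
Fix a point. There $\sigma$ has rank at most $2m$, so $\sigma^m$ is decomposable.
Choose a coframe $e_1,\dots,e_n$ such that $\varphi=\sum\varepsilon_j$, where
$\varepsilon_j=ie_j\wedge\bar e_j$, and such that $\sigma^m$ is a multiple of
$e_1\wedge\dots\wedge e_{2m}$. Then
$c\Lambda=\mu\,\varepsilon_1\wedge\dots\wedge\varepsilon_{2m}$, and the
inequality says $\mu\le1$. Therefore
$$\frac{\varphi^k}{k!}-c\,\Lambda\wedge\frac{\varphi^{k-2m}}{(k-2m)!}
=\sum_{|J|=k}\varepsilon_J-\mu\sum_{|J|=k,\ J\supset\{1,\dots,2m\}}\varepsilon_J$$
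is strongly positive. \qed

\section{Symmetries of non-projective manifolds}

In this section there is no assumption on the dual cones. We show that the
failure of projectivity always produces one of three kinds of symmetry.

\begin{notations}\label{group}{\rm
The graded automorphisms of the algebra $H^*(X,\bR)$ which fix every Hodge class
are the real points of an algebraic group over $\bQ$. Let $G$ be the identity
component of this Lie group and $\fg$ its Lie algebra. The elements of $\fg$ are
derivations which kill the Hodge classes, and in particular $H^{n,n}$.

$G$ contains the circle $S^1$, where $z$ acts on $H^{p,q}(X)$ by $z^{p-q}$.
Therefore $\fg_\bC=\bigoplus\fg^j$, where $\fg^j$ maps $H^{p,q}(X)$ to
$H^{p+j,q-j}(X)$ and $\overline{\fg^j}=\fg^{-j}$. Let $L$ be the identity
component of the centraliser of $S^1$ in $G$. Its complexified Lie algebra is
$\fg^0$.}
\end{notations}

\begin{proposition}\label{fixed}
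(1) $L$ preserves the K\"ahler cone.\\
(2) If some K\"ahler class is killed by $\fg^{-1}$, $\fg^0$ and $\fg^1$, then $X$
is projective.
\end{proposition}

\proof (1) $L$ is connected, and it preserves $H^{1,1}$ and all the functions
$Z\cdot x^{\dim Z}$. Apply (\ref{DP})(1).

(2) For reasons of type the class is killed by all of $\fg$. The subspace of
$H^2(X,\bR)$ killed by $\fg$ is defined over $\bQ$. It lies in $H^{1,1}$ because
$S^1\subset G$. Since it meets the K\"ahler cone, it contains a rational K\"ahler
class, and Kodaira's theorem applies. \qed

\begin{definition}\label{datum}{\rm
Let $\lambda\in\{0,1\}$. A {\it twistor datum of type $\lambda$} consists of an
element $\xi\in\fg^1$, a K\"ahler class $\omega$, a holomorphic $2$-form
$\sigma\ne0$ and a real class $\beta\in H^{1,1}$ such that
$$\xi\omega=\sigma,\qquad \xi\bar\sigma=-\beta,\qquad \xi\beta=\lambda\sigma.$$}
\end{definition}

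Note that $\xi\sigma=0$ by type. Conjugation gives $\bar\xi\omega=\bar\sigma$,
$\bar\xi\sigma=-\beta$ and $\bar\xi\beta=\lambda\bar\sigma$.

\begin{theorem}\label{trichotomy}
If $X$ is not projective, then at least one of the following holds.
\begin{description}
\item{(a)} Some K\"ahler class has an unbounded $L$-orbit.
\item{(b)} There is a twistor datum of type $0$.
\item{(c)} There is a twistor datum of type $1$ in which $\xi$ and $\bar\xi$ are
the root vectors of a homomorphism $SU(2)\to G$.
\end{description}
\end{theorem}

\proof Suppose that (a) fails. Since K\"ahler classes span $H^{1,1}$, the image
of $L$ in $GL(H^{1,1})$ has compact closure. This closure preserves the nef cone,
hence its interior. By averaging we obtain an $L$-invariant K\"ahler class
$\omega$.

By Mostow's theorems [Mo55], [Mo56], the real algebraic group of (\ref{group})
has a Levi subgroup containing $S^1$, and there is a scalar product on
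$H^*(X,\bR)$ for which this Levi subgroup is self-adjoint and $S^1$ is
orthogonal. Thus
$$\fg=\fu\oplus\fk\oplus\fp.$$
Here $\fu$ is an ideal of nilpotent operators, $\fk$ is the Lie algebra of a
compact connected group $K\supset S^1$ of orthogonal operators, and $\fp$
consists of symmetric operators. All three are stable under $S^1$, so
$\fg^1=\fu^1\oplus\fk^1\oplus\fp^1$.

For $\xi\in\fg^1$ put $\sigma=\xi\omega$, $\beta=-\bar\xi\sigma$ and
$\zeta=[\xi,\bar\xi]\in\fg^0$. Since $\zeta\omega=0$, the class $\beta$ is real
and $\xi\bar\sigma=-\beta$. Since $\xi\sigma=0$, we have
$$\xi\beta=-\zeta\sigma.\eqno(1)$$

(I) {\it Assume $\fu^1\omega\ne0$.} Take $\xi\in\fu^1$ with $\sigma\ne0$. The
real operator $i\zeta$ is nilpotent and lies in the Lie algebra of $L$. As $L$
fixes $\omega$, it preserves the positive definite hermitian form
$\tau\cdot\bar\tau\cdot\omega^{n-2}$ on $H^{2,0}(X)$. A nilpotent skew-hermitian
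operator is zero. So $\zeta\sigma=0$, and (1) gives (b).

\medskip
(II) {\it Assume $\fk^1\omega\ne0$.} Choose a maximal torus of $K$ containing
$S^1$. It lies in $L$, and $\fk^1$ is a sum of root spaces. So we can take a root
vector $\xi\in\fk^1$ with $\sigma\ne0$. Let $\chi$ be its root. Then $\sigma$ has
weight $\chi$, and $\zeta$ lies in the Cartan subalgebra. By (1),
$\xi\beta=-\chi(\zeta)\sigma$. On $\fk_\bC$ we have $\bar\xi=-\xi^*$, so
$-\chi(\zeta)=\chi([\xi,\xi^*])>0$. After rescaling $\xi$ this number is $1$,
which gives (c).

\medskip
(III) {\it Assume $\fu^1\omega=\fk^1\omega=0$.} We show that $X$ is projective.

First, $\fu^1$ and $\fk^1$ kill all of $H^2(X,\bC)$. Indeed, let $\xi$ lie in one
of them and put $N=\xi+\bar\xi$. As $N\omega=0$, the operator $N$ is skew for
$Q(x,y)=x\,y\,\omega^{n-2}$ and preserves the primitive cohomology. The latter is
the $Q$-orthogonal sum of $P_+=(H^{2,0}\oplus H^{0,2})_\bR$, where $Q>0$, and of
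its $(1,1)$-part $P_-$, where $Q<0$. Since $N$ maps $P_\pm$ to $P_\mp$, it is
symmetric for the scalar product $Q|_{P_+}\oplus(-Q|_{P_-})$. So $N$ is
diagonalisable over $\bR$ on $H^2(X,\bR)$. But elements of $\fu$ or of $\fk$ have
no non-zero real eigenvalue. Hence $N$, and by type also $\xi$, vanishes on
$H^2$.

Now let $(\xi_l)$ be a basis of $\fp^1$, and consider the real operator
$$\Delta=\sum_l(\xi_l\bar\xi_l+\bar\xi_l\xi_l)$$
on $H^{1,1}$. As $\bar\xi_l=\xi_l^*$, it is symmetric and semi-positive, and its
kernel is killed by all $\xi_l$ and $\bar\xi_l$. So $x_t=e^{-t\Delta}\omega$
converges for $t\to\infty$ to a class $x_\infty$ killed by $\fg^{\pm1}$.

Let $Z$ be a subvariety of dimension $q$. Expanding the identities
$Z\cdot\xi_l\bar\xi_l(x_t^q)=Z\cdot\bar\xi_l\xi_l(x_t^q)=0$ by the Leibniz rule,
we find
$$\frac{d}{dt}\,Z\cdot x_t^q=-q\,Z\cdot x_t^{q-1}\cdot\Delta x_t
=2q(q-1)\sum_l Z\cdot x_t^{q-2}\cdot(\xi_lx_t)\cdot\overline{(\xi_lx_t)}.$$
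The classes $\xi_lx_t$ are holomorphic $2$-forms. So the right hand side is
non-negative as long as $x_t$ is K\"ahler. If $x_t$ is K\"ahler for
$t<t_0\le\infty$, it follows that $Z\cdot x_{t_0}^q\ge Z\cdot\omega^q>0$ for all
$Z$, and $x_{t_0}$ is K\"ahler by (\ref{DP})(1). Hence $x_\infty$ is K\"ahler.

Finally $L$ normalises $\fg^{\pm1}$. So the average of $x_\infty$ over the
closure of $L$ is a K\"ahler class killed by $\fg^{\pm1}$ and by $\fg^0$. By
(\ref{fixed})(2), $X$ is projective. \qed

\section{Interior points and projectivity}

We now test an interior point against the three cases of (\ref{trichotomy}).
Given a twistor datum of type $\lambda$, let $m\ge1$ be maximal with
$\sigma^m\ne0$, so that $2m$ is the generic rank of $\sigma$. Put
$$\Lambda=\frac{(\sigma\bar\sigma)^m}{(m!)^2},\qquad
\omega_t=\omega+t\beta,\qquad u=u(t)=t+\frac{\lambda t^2}{2}.$$
For a Hodge class $A$ of dimension $q$ define the polynomial
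$$f_A(w)=\sum_{0\le j\le q/2}
\frac{A\cdot(\sigma\bar\sigma)^j\cdot\omega^{q-2j}}{(j!)^2\,(q-2j)!}\;w^j.$$
Its degree is at most $\min(m,\lfloor q/2\rfloor)$. Let $c_A$ be the coefficient
of $w^m$. Note that $c_X>0$.

\begin{proposition}\label{path}
(1) For every Hodge class $A$ of dimension $q$ we have
$A\cdot\omega_t^q/q!=f_A(u(t))$.\\
(2) $\Lambda\beta=0$. Hence $A\cdot\Lambda\,\omega_t^{q-2m}/(q-2m)!=c_A$ if
$q\ge2m$.\\
(3) $\omega_t$ is K\"ahler for all $t\ge0$. The class $\beta$ is nef, of
numerical dimension $\nu=(1+\lambda)m$.
\end{proposition}

\proof (1) For real $t,z$ let $x=\omega_t+z(\sigma+\bar\sigma)$. By type,
$A\cdot x^q/q!=P(t,z^2)$ for a polynomial $P(t,w)$, and $P(0,w)=f_A(w)$. For
$N=\xi+\bar\xi\in\fg$ the relations (\ref{datum}) give
$$Nx=(1+\lambda t)(\sigma+\bar\sigma)-2z\beta.$$
So the identity $A\cdot x^{q-1}\cdot Nx=0$ becomes
$\partial P/\partial t=(1+\lambda t)\,\partial P/\partial w$. Thus $P(t,w-u(t))$
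does not depend on $t$, and $P(t,0)=P(0,u(t))$.

(2) Applying $\bar\xi$ to $\sigma^{m+1}=0$ gives $\sigma^m\beta=0$.

(3) The forms $\sigma^j\wedge\bar\sigma^j$ are weakly positive. So for a
subvariety $Z$ the coefficients of $f_Z$ are non-negative, and $f_Z(0)>0$. By (1)
and (\ref{DP})(1), $\omega_t$ is K\"ahler for $t\ge0$. Hence $\beta$ is nef. By
(\ref{basic})(3), its numerical dimension is the degree in $t$ of
$\omega_t^n=n!f_X(u(t))$. \qed

\begin{theorem}\label{key}
Let $0<k<n$. Assume that $X$ is not projective and that $\sK^*_k(X)$ has a
rational interior point $\alpha$. Then case (c) of (\ref{trichotomy}) holds, $k$
is even, and $k<2m$.
\end{theorem}

\proof Put $p=n-k$. We use the inequality $(*)$ of (\ref{basic}) throughout.

\medskip
(I) {\it Case (a) is impossible.} Let $\omega$ be any K\"ahler class, let
$g\in L$, and put $s_j=(g\omega)^j\omega^{n-j}$. The class $g\omega$ is K\"ahler
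and $\alpha\cdot(g\omega)^k=\alpha\cdot\omega^k$. So $s_k$ is bounded
independently of $g$, by $(*)$. Moreover $s_n=\omega^n$. By (\ref{HI}),
$$s_1^{\,n-k}s_n^{\,k-1}\le s_k^{\,n-1}.$$
As $k<n$, this bounds $s_1=g\omega\cdot\omega^{n-1}$, and hence $g\omega$.

\medskip
By (\ref{trichotomy}) we therefore have a twistor datum as in (b) or (c).

\medskip
(II) {\it Suppose $k<2m$.} By (\ref{path})(3), the polynomial
$\omega^p\cdot\omega_t^k$ has non-negative coefficients and degree $\min(k,\nu)$
in $t$. By (\ref{path})(1), the degree of $\alpha\cdot\omega_t^k$ is at most
$(1+\lambda)\lfloor k/2\rfloor$. Applying $(*)$ to $\omega_t^k$ and letting
$t\to\infty$, we get
$$\min\bigl(k,(1+\lambda)m\bigr)\le(1+\lambda)\lfloor k/2\rfloor.$$
For $\lambda=0$ this is false, since $\lfloor k/2\rfloor$ is smaller than both
$k$ and $m$. For $\lambda=1$ it says that $k$ is even. This is the assertion.

\medskip
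(III) {\it Suppose $k\ge2m$.} We derive a contradiction. For $t\ge0$ and $q\ge2m$
put
$$\Theta_t^{(q)}=\frac{\omega_t^q}{q!}
-u^m\Lambda\,\frac{\omega_t^{q-2m}}{(q-2m)!}.$$
By (\ref{path}), every Hodge class $A$ of dimension $q$ satisfies
$$A\cdot\Theta_t^{(q)}=f_A(u)-c_Au^m.\eqno(2)$$
For a subvariety $Z$, the right hand side is at least
$f_Z(0)=Z\cdot\omega^q/q!$. For fixed $t$ choose $C\ge1$ such that
$C\omega-\omega_t$ is K\"ahler. Then $Z\cdot\omega^q\ge C^{-n}Z\cdot\omega_t^q$
for all $Z$. So (\ref{difference}) applies with $x=\omega_t$ and $c=u^m$, and
$$\Theta_t:=\Theta_t^{(k)}\in\oK_k(X).$$
On the other hand, (2) gives for $t\to\infty$
$$\alpha\cdot\Theta_t=O(u^{m-1}).\eqno(3)$$

It remains to see that $M(t)=\omega^p\cdot\Theta_t/p!$ grows faster. Since
$s\omega+\omega_t=(1+s)\,\omega_{t/(1+s)}$, the number
$\omega^p\omega_t^k/(p!\,k!)$ is the coefficient of $s^p$ in the polynomial
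$$\Phi(s,t)=(1+s)^nf_X\Bigl(u\Bigl(\frac{t}{1+s}\Bigr)\Bigr).$$
By (\ref{path})(2), the second term of $\Theta_t$ contributes
$-c_X\binom{n-2m}{p}u^m$ to $M(t)$.

If $\lambda=0$, then $\Phi=c_Xt^m(1+s)^{n-m}$ up to terms of lower degree in $t$.
Hence
$$M(t)=c_X\Bigl[\binom{n-m}{p}-\binom{n-2m}{p}\Bigr]t^m+O(t^{m-1}).$$

If $\lambda=1$, then $u^m=2^{-m}(t^{2m}+2m\,t^{2m-1})+O(t^{2m-2})$, and
$$\Phi=2^{-m}c_X\bigl(t^{2m}(1+s)^{n-2m}+2m\,t^{2m-1}(1+s)^{n-2m+1}\bigr)$$
up to terms of degree at most $2m-2$ in $t$. The terms in $t^{2m}$ cancel, and
$$M(t)=2^{1-m}m\,c_X\binom{n-2m}{p-1}t^{2m-1}+O(t^{2m-2}).$$

Since $1\le p\le n-2m$, the leading coefficient is positive in both cases. So
$M(t)/u^{m-1}\to+\infty$. Together with (3) this contradicts $(*)$. \qed

In the situation of (\ref{key}), $k$ is even and $k\le2m-2\le n-2$. This proves
Theorem \ref{main}(1).

\section{Structure of the exceptional manifolds}

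In this section $X$ is not projective and $\alpha\in\Int\sK_k^*(X)$ is rational.
We fix the twistor datum given by (\ref{key}). The relations (\ref{datum}) with
$\lambda=1$ show that $\sigma,\beta,\bar\sigma$ span the adjoint representation
of $SU(2)$. With (\ref{path})(3) this gives Theorem \ref{structure}(1).

Since $u(t)$ is now quadratic, (\ref{path})(1) has the following consequence. It
is a numerical counterpart of the fact that trianalytic subvarieties of
hyperk\"ahler manifolds have even dimension [Ve95].

\begin{corollary}\label{even}
For every Hodge class $A$ of dimension $q$, the polynomial $A\cdot\omega_t^q$ is
zero or has even degree in $t$. In particular $A\cdot\beta^q=0$ if $q$ is odd.
\end{corollary}

\begin{proposition}\label{additive}
Let $\pi:\hat X\to X$ be a modification with $\hat X$ a K\"ahler manifold, and
let $H$ be a rational nef class on $\hat X$. If $H^d\ne0$, then
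$H^d\cdot\pi^*\beta^{2m}\ne0$. In particular $d\le n-2m$.
\end{proposition}

\proof Write $\beta$ for $\pi^*\beta$. For $0\le l\le d$ let $\nu_l$ be the
largest $j$ with $H^l\beta^j\ne0$. Then $2m=\nu_0\ge\nu_1\ge\dots\ge\nu_d$. By
(\ref{basic})(3), applied with $x=\pi^*\omega$, the number $\nu_l$ is the degree
of $\pi_*(H^l)\cdot\omega_t^{n-l}$. So all $\nu_l$ are even by (\ref{even}). It is
therefore enough to show $\nu_{l+1}\ge\nu_l-1$ for $l<d$.

Suppose that $j:=\nu_{l+1}\le\nu_l-2$. Let $\hat\omega$ be a K\"ahler class on
$\hat X$ and put
$$Q(x,y)=x\,y\,H^l\beta^j\hat\omega^{\,n-l-j-2}.$$
Then $Q(\beta,\beta)>0$, $Q(H,\beta)=0$ and $Q(H,H)\ge0$. By (\ref{HI}), $Q$ is
semi-negative on $\beta^\perp$. So $H$ is isotropic and lies in the kernel of
$Q$. But $H^{l+1}\beta^j\ne0$ gives $Q(H,\hat\omega)>0$, a contradiction. \qed

\noindent{\bf Proof of (\ref{main})(2).} Choose $\hat X$ with a holomorphic map
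onto a projective variety of dimension $a(X)$, and let $H$ be the pull-back of an
ample class. Then $H^{a(X)}\ne0$. By (\ref{additive}),
$a(X)\le n-2m\le n-k-2$. \qed

\noindent{\bf Proof of (\ref{structure})(2).} Let $H\ne0$ be a rational nef class
on $X$. By (\ref{additive}), $H\beta^{k-1}$ is a non-zero element of $\oK_k(X)$.
So $\alpha\cdot H\cdot\beta^{k-1}>0$. But $\alpha\cdot H$ is a Hodge class of odd
dimension $k-1$, which contradicts (\ref{even}). \qed

\noindent{\bf Proof of (\ref{transverse}).} Let $\Omega$ be the transverse form,
$\alpha$ its class, and $k=n-p$. For a K\"ahler form $\rho$ and small
$\epsilon>0$, the form $\Omega-\epsilon\rho^p$ is weakly positive. So for every
K\"ahler modification $\pi:\hat X\to X$ and every $0\ne\theta\in\oK_k(\hat X)$ we
have, by (\ref{basic})(3),
$$\pi^*\alpha\cdot\theta\ge\epsilon\,\pi^*[\rho]^p\cdot\theta>0.\eqno(4)$$
In particular $\alpha\in\Int\sK_k^*(X)$. Assume that $X$ is not projective. Then
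$k$ is even. If $a(X)>0$, some $\hat X$ carries a rational nef class $H\ne0$. By
(\ref{additive}) and (4), we get $\alpha\cdot\pi_*H\cdot\beta^{k-1}>0$. This
contradicts (\ref{even}). The examples are provided by (\ref{torus}) below. \qed

\section{Examples}

Here we prove Theorem \ref{sharp}. We begin with tori, and then raise the
dimension and the algebraic dimension together by means of $\bP_1$-bundles.

Let $\bH$ be the quaternions and $\Gamma\subset\bH$ the ring of quaternions with
integral coordinates. Fix a purely imaginary unit quaternion $I$ which is not a
real multiple of an element of $\Gamma$. Left multiplication by $I$ makes
$S=\bH/\Gamma$ a complex torus of dimension $2$.

The torus $S$ is not projective. Indeed, the splitting of $H^2(S,\bR)$ into
self-dual and anti-self-dual constant forms is defined over $\bQ$. So is the
identification of the first summand with the imaginary quaternions. The self-dual
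part of a K\"ahler class corresponds to a non-zero multiple of $I$, so it is not
rational.

Let $d\ge2$ and $T=S^d$. For $0\ne v\in\Gamma^d$ the map
$$q_v:T\to S,\qquad q_v(x)=\sum x_lv_l,$$
is a surjective holomorphic homomorphism. Let $\eta$ be the constant positive
$(2,2)$-form on $S$ of volume $1$. Then $q_v^*\eta$ represents the fibres of
$q_v$.

\begin{proposition}\label{torus}
There is a finite set $V\subset\Gamma^d\setminus\{0\}$ such that
$\Omega=\sum_{v\in V}q_v^*\eta$ and all its powers $\Omega^j$, $1\le j\le d$, are
transverse. Moreover $a(T)=0$.
\end{proposition}

\proof Let $P\subset\bH^d$ be a complex plane with basis $x,y$. We claim that the
linear map $q_v$ is injective on $P$ for some $v\in\bH^d$. If $x,y$ are left
linearly independent over $\bH$, then $q_v(x)$ and $q_v(y)$ can be prescribed
arbitrarily. Otherwise $y=cx$ with $c\notin\bR+\bR I$, and any $v$ with
$q_v(x)\ne0$ will do.

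The condition is open in $(v,P)$. So $v$ can be taken rational, hence in
$\Gamma^d$, and by compactness of the Grassmannian a finite set $V$ serves for
all $P$.

Now let $P$ have dimension $2j$. Some $q_v$ with $v\in V$ maps $P$ onto $\bH$,
with kernel of dimension $2j-2$. By induction there are $v_1,\dots,v_j\in V$ such
that $(q_{v_1},\dots,q_{v_j})$ is injective on $P$. So one term of $\Omega^j$ is
positive on $P$, and the others are non-negative.

Finally $T$ contains $S$, so it is not projective. The first part of
(\ref{transverse}) gives $a(T)=0$. \qed

From now on $k\ge2$ is even and $2d=k+2$. We call a compact K\"ahler manifold $Y$
of dimension $>k$ {\it admissible} if
\begin{description}
\item{(i)} there is an effective $k$-cycle on $Y$ whose class lies in
$\Int\sK_k^*(Y)$;
\item{(ii)} there is an effective divisor $F$ on $Y$ with $F\cdot\theta\ne0$ for
all non-zero $\theta\in\oK_j(Y)$, $0\le j\le k-1$.
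\end{description}

\begin{proposition}\label{start}
Some modification $Y$ of $T$ is admissible.
\end{proposition}

\proof Let $\hat S\to S$ be the blow-up of a point, with exceptional curve $e$.
Choose a sequence of blow-ups with smooth centres $\pi:Y\to T$ such that each
$q_v\circ\pi$, $v\in V$, lifts to a holomorphic map $g_v:Y\to\hat S$.

The class $\pi^*[\Omega]$ is represented by a sum of general fibres of the $g_v$.
This is an effective $k$-cycle, and its class is interior by (4). So (i) holds.

Put $F_v=g_v^*e$ and $F=\sum F_v$. Since $e^2=-1$, we have
$\sum F_v^2=-\pi^*[\Omega]$. Let $\theta\in\oK_j(Y)$, $j\le k-1$, with
$F\cdot\theta=0$. By (\ref{basic})(4), $F_v\cdot\theta=0$ for all $v$. Hence
$\pi^*[\Omega]\cdot\theta=0$. For a K\"ahler class $\hat\omega$ on $Y$, (i) now
gives $\theta\,\hat\omega^{k-j}=0$. So $\theta=0$ by (\ref{basic})(3). \qed

\begin{proposition}\label{step}
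If $Y$ is admissible, with divisor $F$, then so is
$Y'=\bP(\sO_Y\oplus\sO_Y(F))$.
\end{proposition}

\proof Let $h:Y'\to Y$ be the projection. Let $D_0$ and $D_\infty$ be the two
disjoint sections given by the summands. Their normal bundles are
$\sO_Y(\pm F)$. We claim:
$$\text{if }\theta\in\oK_j(Y'),\ j\le k,\text{ and }
\theta|_{D_0}=\theta|_{D_\infty}=0,\text{ then }\theta=0.\eqno(5)$$
This is clear for $j=0$. For $j\ge1$ write $\theta=h^*x+D_0\cdot h^*y$. Then
$y=h_*\theta\in\oK_{j-1}(Y)$ by (\ref{basic})(2). Restriction to $D_\infty$ gives
$x=0$. Restriction to $D_0$ then gives $F\cdot y=0$. So $y=0$ by (ii), proving
(5).

Let $Z$ be a cycle on $Y$ as in (i), and let $Z_0$, $Z_\infty$ be its copies in
the two sections. By (5), $Z_0+Z_\infty$ is positive on
$\oK_k(Y')\setminus\{0\}$. This gives (i) for $Y'$. By (\ref{basic})(4) and (5),
the divisor $D_0+D_\infty$ satisfies (ii). \qed

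\noindent{\bf Proof of (\ref{sharp}).} Start from (\ref{start}) and apply
(\ref{step}) $n-k-2$ times. As $\sO_Y(F)$ has a non-zero section, $Y'$ is
bimeromorphic to $Y\times\bP_1$ at each step. We obtain an admissible manifold
$X$ of dimension $n$ which is bimeromorphic to $T\times(\bP_1)^{n-k-2}$. Since
$a(T)=0$, we have $a(X)=n-k-2$. \qed

\begin{remark}{\rm
(1) The form $\Omega$ of (\ref{torus}) is an effective substitute for the
quaternionic $4$-form $\omega_I^2+\omega_J^2+\omega_K^2$ of Kraines [Kr66], which
is transverse on every hyperk\"ahler manifold.

(2) For $k=n-2$, Theorems \ref{main} and \ref{structure} show that an exceptional
$X$ has even dimension, has algebraic dimension $0$, and carries a generically
symplectic holomorphic $2$-form. We have not classified the exceptional
manifolds up to bimeromorphic equivalence. The examples suggest the following
question.}
\end{remark}

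\begin{problem}
Is every non-projective $X$ as in (\ref{main}) bimeromorphic to a fibration with
rationally connected fibres over a possibly singular hyperk\"ahler variety of
dimension at least $k+2$?
\end{problem}

\end{document}
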